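\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=2.8cm]{geometry}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{rmk}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{theoremint}{Theorem}
\newtheorem*{propint}{Proposition}
\newtheorem*{corint}{Corollary}
\theoremstyle{remark}
\newtheorem*{setting}{Setting and notation}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sy}{\mathcal{S}}
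\newcommand{\T}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\ad}{\mathsf{ad}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title{Monodromy of conformal blocks attached to twisted groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the semisimple part of the monodromy group of the projectively flat connection on twisted conformal blocks. It is a product of special linear groups, acting through their standard representations with small multiplicities. This holds for every simple Lie algebra and all but finitely many levels, once the genus or the number of suitably non-trivial marked points is large. The main tool is a finite generation theorem for commutative algebras in braided fusion categories.
\end{abstract}

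\maketitle

\section{Introduction}

The Wess--Zumino--Witten model assigns to a simple and simply connected group $G$ and to a level $\ell$ vector bundles with a projectively flat connection on the moduli of pointed curves \cite{TUY}. Damiolini \cite{D} replaced $G$ by the group scheme obtained from a Galois covering of curves whose group $\Gamma$, cyclic of prime order, acts on $G$. Her main theorem says that the resulting sheaf of covacua is again a vector bundle, now on a Hurwitz stack, with a projectively flat connection over the locus of smooth coverings. Hong and Kumar \cite{HK} extended this to ramified marked points and to all finite groups $\Gamma$ preserving a Borel subgroup. Deshpande and Mukhopadhyay \cite{DM} showed that these bundles form a crossed modular functor and computed their ranks. In this paper we compute the monodromy of the connection.

Without twisting, the monodromy is known to be semisimple \cite{BFS,God}, but its size is known in few cases. In genus zero there are density theorems for the vector representations of classical groups, due to Freedman, Larsen and Wang \cite{FLW} and to Larsen, Rowell and Wang \cite{LRW}. In higher genus the closest result is that of Larsen and Wang \cite{LW}, which treats $\mathfrak{sl}_2$ with $\ell+2$ prime and builds on the irreducibility theorem of Roberts \cite{Rob}. We do not know of an earlier density theorem in genus at least two for a group of higher rank, nor of one for twisted conformal blocks.

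In general the monodromy is not even irreducible \cite{AF}, because the centre $Z$ of $G$ and the automorphisms of the theory produce symmetries of the conformal blocks. Our main result (Theorem \ref{thm-main}) says that, for sufficiently complicated marked curves, these symmetries are the only constraint.

We call \emph{labels} the integrable modules $a_1,\dots,a_n$ attached to the marked points, which include the branch points. The group $Z$ acts on labels by fusion with simple currents, and $Z_a$ denotes the stabilizer of $a$. A label is \emph{small} if the fusion product $a\otimes a^*$ is a sum of simple currents. At large level the small labels at an unramified point are just the simple currents, and there are none at a point whose local monodromy is an outer automorphism. The \emph{size} of a labelled covering of a curve of genus $g$ is $g$ plus the number of labels which are not small.

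\begin{theoremint}
There is $\ell_0=\ell_0(G)$, and for every $\ell\geq\ell_0$ there is $s_0$ depending only on $\ell$ and on the action of $\Gamma$ on $G$, with the following property. For every labelled covering of size at least $s_0$, the space of covacua has a decomposition $\bigoplus_i W_i\otimes M_i$ such that the derived group of the identity component of the monodromy group is $\prod_i \mathrm{SL}(W_i)$, and
\[
\sum_i(\dim M_i)^2\leq |\sA|\,|Z|^{2g+1}\prod_{j=1}^n|Z_{a_j}|.
\]
Here $\sA$ is a finite group of autoequivalences which depends only on $G$ and $\ell$.
\end{theoremint}

In large genus the theorem thus covers all coverings and all labels at once. When $\Gamma$ has prime order and acts by outer automorphisms, it also covers every genus as soon as there are enough branch points. The decomposition is defined by an explicit algebra of symmetries $\Sy=\bigoplus_i\End(M_i)$, constructed in Section \ref{sec-hol}. When there are no symmetries the statement becomes simpler.

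\begin{corint}[Corollary \ref{cor-G2}]
Let $G$ be of type $G_2$ and let $\ell$ be large. For coverings of large size, the monodromy is dense in the projective unitary group of the space of covacua.
\end{corint}

Some condition on the size is necessary, since in genus one with trivial labels the untwisted monodromy is finite. Our bound $s_0$ is not effective, and we do not determine the centre of the monodromy group.

The theorem follows from a description of all flat tensors, that is, of the monodromy invariant endomorphisms of tensor powers of the covacua (Proposition \ref{prop-tensors}).

\begin{propint}
Fix $t$. For coverings of large size, every flat endomorphism of the $t$-th tensor power of the covacua is a sum of permutations of the factors composed with elements of $\Sy^{\otimes t}$.
\end{propint}

To prove this we treat all surfaces simultaneously. Gluing makes the duals of the spaces of flat tensors into a commutative algebra $\N$ in a braided fusion category. Such algebras satisfy an analogue of the Hilbert--Noether theorem (Proposition \ref{prop-HN}).

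\begin{propint}
A graded commutative algebra in a braided fusion category, generated by an object in degree one, is finite over its ring of invariants, and this ring is finitely generated.
\end{propint}

Hence in large size $\N$ is controlled by its quotients of finite length. Their semisimple quotients are \'etale algebras, which we can describe at large level thanks to theorems of Gannon \cite{Gan}, Sawin \cite{Saw} and Davydov, Nikshych and Ostrik \cite{DNO}. This description is given in Section \ref{sec-prelim}. The algebra $\N$ is studied in Section \ref{sec-flat}, and the theorem is proved in Section \ref{sec-mon}.

Several ideas come from elsewhere. The algebra $\N$ is modelled on the ring of components of Hurwitz spaces \cite{EVW} and on the stabilization of coverings in \cite{DT}. The expectation that invariant vectors in large genus come from Lagrangian algebras appears in the physics literature, see \cite{DS}. Koberda and Santharoubane \cite{KS} used the motion of a marked point to prove irreducibility. Recognizing a group from its invariant tensors is Larsen's method, which we use in the form given in \cite{GT,BNRT}.

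\begin{setting}
The following data and conventions are in force everywhere.
\begin{itemize}
\item The ground field is $\CC$. The group $G$ is simple and simply connected, with Lie algebra $\g$ and centre $Z$. We set $\kappa=\ell+h^\vee$.
\item A finite group $\Gamma$ acts on $G$ and preserves a Borel subgroup. The last condition is automatic if $\Gamma$ is cyclic.
\item For fusion categories we follow \cite{EGNO,DGNO}. We write $d_Y$ for the Frobenius--Perron dimension and $\K'$ for the centralizer of a subcategory $\K$. An object is \emph{pointed} if it is a sum of invertible objects. The \emph{monodromy} of two objects is their double braiding. An algebra $A$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\Hom(\one,A)=\CC$. The largest subobject of $A$ lying in a fusion subcategory $\K$ is denoted $A\cap\K$; it is \'etale when $A$ is \cite[Section 3]{DNO}.
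\end{itemize}
\end{setting}

\section{Preliminaries on twisted conformal blocks and their categories}\label{sec-prelim}

\subsection{The crossed modular functor}\label{subsec-MF}

Let $q\colon\widetilde X\to X$ be a $\Gamma$-covering of a smooth connected projective curve of genus $g$, \'etale outside the marked points $p_1,\dots,p_n$. Choose a point over each $p_j$, with local monodromy $\gamma_j\in\Gamma$. A \emph{label} at $p_j$ is an integrable highest weight module $a_j$ of level $\ell$ over the affine Lie algebra twisted by $\gamma_j$. With $\mathfrak h=q_*(\g\otimes\mathcal O_{\widetilde X})^\Gamma$, the \emph{space of covacua} $\VV$ is the space of coinvariants of $\mathfrak h(X\setminus\{p_j\})$ in the tensor product of the $a_j$. The spaces of \cite{D}, where the branch points are not marked, are obtained by attaching the weight $0$ to these points, whenever $0$ is a weight of level $\ell$ there \cite[Theorem A]{HK}.

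The \emph{monodromy group} is the Zariski closure of the inverse image in $\mathrm{GL}(\VV)$ of the projective monodromy of the connection on the Hurwitz stack. Passing to the dual space of conformal blocks does not affect any of our statements.

\begin{defi}
A \emph{$\Gamma$-surface} $\Sigma$ is a compact connected oriented surface with one boundary circle and finitely many interior marked points, together with the following data: a principal $\Gamma$-covering of the complement of the marked points, trivialized at a base point of the boundary, and a label at each marked point. A label refers to a tangent direction and a lift of it; moving the lift by $\delta\in\Gamma$ replaces $a$ by $\delta(a)$. Isomorphisms are isotopy classes of homeomorphisms respecting the boundary, the coverings and the labels. They may permute the marked points. We write $\Sigma\natural\Sigma'$ for the boundary connected sum.
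\end{defi}

By \cite{DM}, twisted conformal blocks form a $\Gamma$-crossed modular functor, in the analytic and in the topological sense. We use this theorem in the following form; see also \cite[Chapter 5]{BK}.

\begin{enumerate}
\item[(a)] The labels with local monodromy $\gamma$ are the simple objects of a category $\C_\gamma$, and $\C=\bigoplus_\gamma\C_\gamma$ is a $\Gamma$-crossed braided fusion category. Its neutral component $\C_1$ is the usual modular category of $\g$ at level $\ell$. We denote its twist by $\theta$.
\item[(b)] Let $\Sigma$ have boundary monodromy $\gamma$. Capping off the boundary with a labelled point gives a functor of that label, which is represented by an object $V(\Sigma)\in\C_\gamma$. Isomorphisms of $\Gamma$-surfaces act on these objects up to scalars, and changing the trivialization by $\delta$ replaces $V(\Sigma)$ by $\delta(V(\Sigma))$. If $\gamma=1$, then $\Hom(\one,V(\Sigma))$ is the space $\VV$ of the closed surface. The action of $\Aut(\Sigma)$ on it is the projective monodromy, up to subgroups of finite index.
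\item[(c)] The gluing isomorphisms are associative and compatible with homeomorphisms. In particular a subsurface $\Sigma'$ with one boundary circle behaves as a point labelled by $V(\Sigma')$. We have $V(\Sigma\natural\Sigma')=V(\Sigma)\otimes V(\Sigma')$, and the exchange of the two summands induces the crossed braiding. A disc with one label $a$ has object $a$. A one-holed torus with monodromies $\alpha,\beta$ has object
\[
F_{\alpha,\beta}=\bigoplus_{b\in\mathrm{Irr}(\C_\alpha)}b\otimes\beta(b)^*,
\]
where $b$ is the label along the meridian. We set $F=F_{1,1}$.
\end{enumerate}

The category $\C_1$ is unitary; at the large levels considered here this follows from \cite{Fin,Wen}. Monoidal equivalences between unitary fusion categories, and monoidal isomorphisms between such equivalences, can be taken unitary \cite{Reu}. Graded extensions of a unitary fusion category are unitary \cite{GHR,Reu}, and so are all its braidings \cite{Gal}. Applying the last fact to the equivariantization of $\C$, we may assume that $\C$, the action of $\Gamma$ and the crossed braiding are unitary.

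\subsection{Representations of large level}

Let $\B\subset\C_1$ be spanned by the weights in the root lattice, and let $\ad\in\B$ correspond to the adjoint representation. For $\ell\geq3$ the invertible objects of $\C_1$, or \emph{simple currents}, form a group isomorphic to $Z$. The subcategory which they span and $\B$ are centralizers of each other. Moreover $\B$ is the neutral component of the grading of $\C_1$ by the character group $\widehat Z$. We call a simple object of $\C_1$ \emph{fixed} if its stabilizer in $Z$ is not trivial. For a simple object $a\in\C_1$ we define a probability measure on $\mathrm{Irr}(\C_1)$ by
\[
\nu_a(c)=\dim\Hom(c,a^*\otimes a)\,d_c/d_a^2 .
\]

\begin{lem}\label{lem-level}
The following hold for all sufficiently large $\ell$.
\begin{enumerate}
\item Every fusion subcategory of $\C_1$ which is not pointed contains $\B$.
\item Every connected \'etale algebra in $\C_1$ is pointed.
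\item If $a$ is fixed, the set of objects which are fixed or invertible has $\nu_a$-measure less than $1/|Z|$.
\item If $\lambda$ is simple and $d_\lambda\leq|Z|\dim\g$, then $\lambda$ is not fixed and $\theta_\lambda\theta_{\ad}\neq1$.
\item The object $\ad$ occurs in $\ad\otimes\ad$, and each $\widehat Z$-component of $\C_1$ has a non-invertible simple object.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the classification of \cite{Saw}, part (2) is the main theorem of \cite{Gan}, and (5) is clear.

Let $K\subset G$ be a maximal compact subgroup and put $x_\lambda=\exp(2\pi i(\lambda+\varrho)/\kappa)\in K$, where $\varrho$ is the Weyl vector. The simple current attached to $z\in Z$ multiplies the conjugacy class of $x_\lambda$ by $z$. We view $\nu_a$ as a measure on conjugacy classes. The Verlinde formula gives
\[
\int\chi_\mu\,d\nu_a=|\chi_\mu(x_a)|^2/d_\mu
\]
for the character $\chi_\mu$ of every weight $\mu$ of level $\ell$. Suppose that (3) fails along a sequence of levels. We may assume that $x_a$ tends to some $x$. It is not central, because it is conjugate to $zx$ for some $z\neq1$. As $d_\mu\to\chi_\mu(1)$, the measures $\nu_a$ converge weakly to the law of $y=kxk^{-1}x^{-1}$, for $k\in K$ Haar distributed. The condition that $y$ is conjugate to $zy$, for a given $z\neq1$, is real analytic in $k$ and fails at $k=1$. The condition $y\in Z$ is real analytic and does not hold identically. So these conditions define a closed null set. The classes of the fixed and of the invertible objects eventually lie in any neighbourhood of this set, and their measure tends to $0$. This proves (3).

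In the formula
\[
d_\lambda=\prod_{\alpha>0}\frac{\sin(\pi(\lambda+\varrho|\alpha)/\kappa)}{\sin(\pi(\varrho|\alpha)/\kappa)}
\]
every factor is bounded below by a positive constant. If $d_\lambda$ is bounded, then so is every factor, and $x_\lambda$ is within $O(1/\kappa)$ of $Z$. Thus $\lambda$ is not fixed, and $\lambda=J\otimes\mu$ for a simple current $J$ and a weight $\mu$ in a finite set independent of $\ell$. Then $\theta_\lambda\theta_\ad$ is a $2|Z|$-th root of unity times $e^{2\pi ic/\kappa}$, with $c$ positive and bounded. This proves (4).
\end{proof}

From now on we assume that the conclusions of Lemma \ref{lem-level} hold.

\begin{rmk}
By (3), a small label in $\C_1$ is invertible. If $a\in\C_\gamma$ is small, the isomorphism $\lambda\otimes a\cong\gamma(\lambda)\otimes a$ shows that $\gamma(\lambda)$ lies in the $Z$-orbit of $\lambda$ for every simple $\lambda\in\C_1$. At large level this is impossible when $\gamma$ is outer.
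\end{rmk}

The M\"uger centre of $\B$ is spanned by the simple currents which it contains. Those with trivial twist span a Tannakian subcategory $\T=\Rep(N)$, with $N$ abelian. Let
\[
\Phi\colon\B\to\B_0
\]
be the de-equivariantization by $\T$. The M\"uger centre $\E_0$ of $\B_0$ is $\mathrm{Vec}$ or $\mathrm{sVec}$. Its invertible objects act freely on the simple objects of $\B_0$, since the odd line changes the sign of the twist.

\begin{lem}\label{lem-core}
The category $\B_0$ has no connected \'etale algebra other than $\one$, and each of its proper fusion subcategories lies in $\E_0$. It has no non-trivial grading, and it is not braided equivalent to its reverse.
\end{lem}

\begin{proof}
A connected \'etale algebra in $\B_0$ is a connected \'etale algebra in $\B$ containing the regular algebra of $\T$. By Lemma \ref{lem-level}(2) it lies in $\T$, so it equals the regular algebra.

The $N$-stable fusion subcategories of $\B_0$ correspond to the fusion subcategories of $\B$ containing $\T$. By Lemma \ref{lem-level}(1) the proper ones lie in $\E_0$. In particular $\E_0$ contains all invertible objects. By the first paragraph and Deligne's theorem, every symmetric subcategory is pointed, hence lies in $\E_0$.

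Let $\K\not\subset\E_0$ be a fusion subcategory. The categories $\K\cap\K'$ and $\K'\cap\K''$ are symmetric, so they lie in $\E_0$. By the double centralizer theorem $\K$ and $\K'$ generate $\B_0$. For simple $Y\in\K$ and $Y'\in\K'$ the only common summand of $Y\otimes Y^*$ and $Y'\otimes Y'^*$ is $\one$, so $Y\otimes Y'$ is simple. Therefore the simple generator $\Phi(\ad)$ of $\B_0$ has the form $Y\otimes Y'$. The object $Y$ is not invertible, as otherwise $\K'=\B_0$. It occurs in some $\Phi(\lambda)$ with $d_\lambda\leq|Z|d_Y\leq|Z|\dim\g$. By Lemma \ref{lem-level}(4), $\lambda$ is not fixed, so $Y=\Phi(\lambda)$. Thus $Y$ generates an $N$-stable subcategory, and $\K=\B_0$.

There is no grading because the generator $\Phi(\ad)$ occurs in its square. An equivalence with the reverse category would give a simple object of dimension $d_\ad$ and twist $\theta_\ad^{-1}$, against Lemma \ref{lem-level}(4).
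\end{proof}

\begin{defi}
We denote by $\sA$ the group of isomorphism classes of braided autoequivalences of $\B_0$.
\end{defi}

This group is finite by Ocneanu rigidity \cite[Chapter 9]{EGNO}. Since $\B_0$ has no grading, monoidal isomorphisms between autoequivalences are unique, so $\sA$ acts canonically on $\B_0$. The equivariantization $\T^\Gamma$ is $\Rep(\widetilde\Gamma)$ for an extension $\widetilde\Gamma$ of $\Gamma$ by $N$. We have $\B^\Gamma=\B_0^{\widetilde\Gamma}$, where $\widetilde\Gamma$ acts through a homomorphism to $\sA$.

\subsection{\'Etale algebras in products}

For a braided or crossed braided category $\K$, let $\overline\K$ be the opposite category, with the same tensor product and the inverse constraints. In the braided case duality identifies $\overline\K$ with the reverse of $\K$. Each $\sigma\in\sA$ defines a connected \'etale algebra
\[
L_\sigma=\bigoplus_{Y\in\mathrm{Irr}(\B_0)}Y\boxtimes\overline{\sigma(Y)}\in\B_0\boxtimes\overline\B_0 .
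\]
It is characterized by
\begin{equation}\label{eq-L}
\Hom(U\boxtimes\overline{U'},L_\sigma)=\Hom(\sigma(U),U'),
\end{equation}
the multiplication corresponding to the tensor product of morphisms. Its automorphisms are the monoidal automorphisms of $\sigma$, so they are trivial.

We use \cite[Theorem 3.6]{DNO} in the following form. Let $A\in\K_1\boxtimes\K$ be a connected \'etale algebra with $A\cap\K_1=\one$. Then $A$ is the graph, formed as $L_\sigma$ above, of a braid reversing equivalence from a fusion subcategory of $\K_1$ onto a fusion subcategory of the category of local $(A\cap\K)$-modules.

An object of a product of categories is \emph{active} at a position if one of its simple summands has a non-invertible component there.

\begin{lem}\label{lem-match}
Let $A\in\B_0^{\boxtimes t}\boxtimes\overline\B_0^{\boxtimes t}$ be a connected \'etale algebra which is active at every position. There are a unique permutation $\pi\in S_t$ and unique $\sigma_1,\dots,\sigma_t\in\sA$ with the following property: the intersection of $A$ with the product of the $i$-th factor $\B_0$ and the $\pi(i)$-th factor $\overline\B_0$ is $L_{\sigma_i}$. In particular $A$ contains $\boxtimes_iL_{\sigma_i}$.
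\end{lem}

\begin{proof}
We argue by induction, allowing the ambient category to be $\K_1\boxtimes\dots\boxtimes\K_{2t}\boxtimes\E$, where each $\K_i$ is $\B_0$ or $\overline\B_0$ and $\E$ is pointed and symmetric. Choose a summand $Y_1\boxtimes\dots\boxtimes Y_{2t}\boxtimes e$ of $A$ whose set $I$ of non-invertible positions is non-empty and minimal, say with $1\in I$. For $i\notin I$ replace $\K_i$ by its pointed part. Write the resulting subcategory as $\K_1\boxtimes\K$, and let $A'$ be its intersection with $A$.

By Lemma \ref{lem-core}, $A'\cap\K_1=\one$. By minimality $A'\cap\K$ is pointed, hence transparent. Its local modules therefore form a de-equivariantization of $\K$. Simple objects stay simple in it, and each $\K_j$ with $j\in I\setminus\{1\}$ embeds in it. Since $Y_1$ generates $\K_1$, the algebra $A'$ is the graph of an equivalence from all of $\K_1$ onto a subcategory $\mathcal L$, which contains the image of $Y_2\boxtimes\dots\boxtimes e$. This image is not invertible, so there is $j\in I\setminus\{1\}$. Then $\mathcal L$ contains $Y_j\otimes Y_j^*$, which generates $\K_j$, and $\mathcal L=\K_j$ by comparing dimensions. It follows that $A\cap(\K_1\boxtimes\K_j)$ is the graph of a braid reversing equivalence $\K_1\to\K_j$. By Lemma \ref{lem-core} one of the two factors is $\B_0$ and the other is $\overline\B_0$, and the graph is some $L_\sigma$.

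Every simple $L_\sigma$-module in $\K_1\boxtimes\K_j$ is free on a simple object of $\K_1$, and it is local only if that object is transparent. So $A$ is a connected \'etale algebra in the product of the remaining $\K_i$ with $\E\boxtimes\E_0$, and the induction applies. The same description shows that in a summand of $A$ the components at $1$ and $j$ are either both invertible or both not invertible. This gives the uniqueness.
\end{proof}

\section{The holonomy of an additional point}\label{sec-hol}

Let $\Sigma$ be a $\Gamma$-surface of genus $g$ with labels $a_1,\dots,a_n$, and put $V=V(\Sigma)$. Adding a point labelled by $X\in\C_1$ in a small disc $D$ at the base point replaces $V$ by $X\otimes V$. Moving it along a framed loop $c$ with monodromy $\gamma$ gives the \emph{holonomy}
\[
H_X(c)\colon X\otimes V\to\gamma(X)\otimes V,
\]
which is natural in $X$. An automorphism $f$ of $\Sigma$ conjugates $H_X(c)$ to $H_X(f(c))$.

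\subsection{Irreducibility and unitarity}

\begin{lem}\label{lem-bend}
Let $Y,Y'\in\C_\gamma$ be simple and let $\phi\colon Y\otimes U\to Y'\otimes U'$ be non-zero. Suppose that for every simple $X\in\C_1$ the map $1_X\otimes\phi$ intertwines the monodromies of $X$ with $Y$ and with $Y'$, up to a scalar $\chi(X)$. Then $Y\cong Y'\otimes J$ for a simple current $J$ which determines $\chi$. If $\chi=1$, then $Y\cong Y'$ and $\phi=1_Y\otimes\phi'$ for some $\phi'$.
\end{lem}

\begin{proof}
By duality $\phi$ is a map $Y'^*\otimes Y\to U'\otimes U^*$. The hypothesis says that it factors through the summands $J$ of $Y'^*\otimes Y\in\C_1$ whose monodromy with each $X$ is $\chi(X)$. For such $J$ the object $J\otimes J^*$ is transparent. As $\C_1$ is modular, $J$ is invertible, and $J=\one$ if $\chi=1$.
\end{proof}

\begin{prop}\label{prop-irr}
There is a unitary structure on $V$ for which all holonomies are unitary. An endomorphism of $V$ commuting with all holonomies is a scalar. The group $\Aut(\Sigma)$ acts on $V$ by scalar multiples of unitary maps.
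\end{prop}

\begin{proof}
Write $\Sigma$ as a boundary connected sum of discs and one-holed tori. Then $V$ is a direct sum, indexed by the meridian labels $(b_1,\dots,b_g)$, of tensor products of $n+2g$ simple objects, which we call strands. By gluing, the holonomies are composed of twists of $X$, of braidings of $X$ with a strand, and of the isomorphisms
\[
X\otimes F_{\alpha,\beta}\cong\bigoplus_{b,b'}\Hom(b',X\otimes b)\otimes b'\otimes\beta(b)^*\cong F_{\alpha,\beta}\otimes\beta(X)
\]
which carry the point through a handle. The second identification is Frobenius reciprocity, which rescales norms by a square root of $d_{b'}/d_b$. So all these maps are unitary once we weight the summand $b$ of each handle by $\sqrt{d_b}$.

Let $\phi$ commute with the holonomies. The loops around the strands preserve each summand of $V$. We apply Lemma \ref{lem-bend} to the components of $\phi$, one strand after the other. We find that $\phi$ is diagonal and acts by a scalar on each summand. The passage through a handle has a non-zero component from $b$ to $b'$ whenever $X$ occurs in $b'\otimes b^*$, so these scalars agree.

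If $f$ is induced by an automorphism of $\Sigma$, then $f^*f$ commutes with the holonomies and is a scalar.
\end{proof}

For the rest of this section the boundary monodromy of $\Sigma$ is trivial. For a simple current $J$, let $\Sy^J$ be the space of maps $\phi\colon V\to V\otimes J$ which commute with $H_X(c)$ for all $X\in\B$ and all $c$.

\begin{lem}\label{lem-lines}
The space $\Sy^J$ is a direct sum of at most $|Z|^{2g}\prod_j|Z_{a_j}|$ lines, which are permuted by $\Aut(\Sigma)$. In its definition it suffices to take a single $X\in\B$ which is not pointed.
\end{lem}

\begin{proof}
For $Y\in\C_1$ and $\phi\in\Hom(V,V\otimes J)$ put
\[
\phi^{Y,c}=(H_Y(c)^{-1}\otimes1_J)(1\otimes\phi)H_Y(c),\qquad E_c(Y)\phi=d_Y^{-1}\operatorname{tr}_Y(\phi^{Y,c}).
\]
For the normalized trace inner products, $\phi\mapsto\phi^{Y,c}$ is an isometry. The normalized partial trace is the orthogonal projection onto the maps of the form $1_Y\otimes\psi$. Hence $E_c(Y)$ is a contraction, and for $|\zeta|=1$
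\begin{equation}\label{eq-CS}
E_c(Y)\phi=\zeta\phi\quad\Longleftrightarrow\quad\phi^{Y,c}=\zeta\,1_Y\otimes\phi .
\end{equation}

Let $c$ and $c'$ be among the $2g+n$ standard generators of the fundamental group. The composite $E_c(Y)E_{c'}(Y')$ is defined in the same way by a surface braid with two strands, in which two points travel successively along $c$ and $c'$. Because of the trace, it does not change when this braid is multiplied on either side by a braid in $D$. The generators are represented by disjoint arcs with endpoints on $D$, and motions along disjoint arcs commute. So all the operators $E_c(Y)$ commute. Taking two parallel arcs gives $E_c(Y)E_c(Y')=E_c(Y\otimes Y')$.

The operator $E_c(Y\oplus Y')$ is a convex combination of $E_c(Y)$ and $E_c(Y')$. So the objects $Y$ with $E_c(Y)\phi=\phi$ are closed under tensor products and summands. With Lemma \ref{lem-level}(1) this proves the last assertion.

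By \eqref{eq-CS}, $\Sy^J$ is the common fixed space of the $E_c(X)$ with $X\in\B$, so all the $E_c(Y)$ preserve it. For simple $Y,Y'$ of the same degree in $\widehat Z$ we have $E_c(Y)E_c(Y'^*)=1$ on $\Sy^J$. We obtain an action of $\widehat Z^{2g+n}$ on $\Sy^J$. By \eqref{eq-CS} its eigenvectors are exactly the elements which commute up to scalars with the holonomies of all simple objects along all loops. This set is stable under $\Aut(\Sigma)$.

If $\phi$ and $\psi$ are eigenvectors with the same character, then $\phi^*\phi$ and $\phi^*\psi$ are scalars by Proposition \ref{prop-irr}. Since $V$ and $V\otimes J$ have the same dimension, $\phi$ is invertible, and $\psi$ is a multiple of it. Finally, for the generator around the $j$-th marked point, choose a decomposition of $\Sigma$ in which $a_j$ is the first strand. Lemma \ref{lem-bend} then leaves at most $|Z_{a_j}|$ characters for this generator.
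\end{proof}

\subsection{The algebra of symmetries}\label{subsec-sym}

The object $X_0=\bigoplus_{\sigma\in\sA}\sigma(\Phi(\ad))$ has a unitary $\sA$-equivariant structure $u_\sigma\colon\sigma(X_0)\to X_0$. Restricting it to $\widetilde\Gamma$ gives a $\Gamma$-equivariant object $X\in\B$ with $\Phi(X)=X_0$. By equivariance the holonomies of $X$ are automorphisms of $X\otimes V$. They preserve $X\otimes(V\cap\B)$. Put $V_0=\Phi(V\cap\B)$, and let $h(c)$ be the resulting unitary automorphisms of $X_0\otimes V_0$. For $\sigma\in\sA$ we set
\[
\widetilde\Sy_\sigma=\{\phi\colon\sigma(V_0)\to V_0\mid(u_\sigma\otimes\phi)\circ\sigma(h(c))=h(c)\circ(u_\sigma\otimes\phi)\text{ for all }c\}.
\]

The sum $\widetilde\Sy=\bigoplus_\sigma\widetilde\Sy_\sigma$ is a $*$-algebra. It acts on $\Hom(\one,V_0)$ by $v\mapsto\phi\circ\sigma(v)$. The maps defining the $N$-equivariant structure of $V_0$ belong to $\widetilde\Sy$. Their average $e$ acts as the orthogonal projection onto $\VV=\Hom(\one,V)$.

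\begin{defi}
The \emph{algebra of symmetries} $\Sy$ is the image of $e\widetilde\Sy e$ in $\End(\VV)$. It is a unital $*$-subalgebra.
\end{defi}

Let $\M$ be the closure of the group of all unitary automorphisms of $V$ which represent elements of $\Aut(\Sigma)$. Let $\M'$ be the derived group of its identity component.

\begin{prop}\label{prop-sym}
The algebra $\Sy$ is normalized by $\M$ and centralized by $\M'$. Its dimension is at most $|\sA|\,|Z|^{2g+1}\prod_j|Z_{a_j}|$.
\end{prop}

\begin{proof}
Automorphisms of $\Sigma$ permute the $h(c)$. So $\M$ acts on $\widetilde\Sy$ by graded automorphisms, and it fixes $e$. For $U\in\B$ we have $\End(\Phi(U))=\bigoplus_{J\in\mathrm{Irr}(\T)}\Hom(U,U\otimes J)$. Hence $\widetilde\Sy_1$ is a subrepresentation of $\bigoplus_J\Sy^J$. By Lemma \ref{lem-lines} its dimension is at most $|Z|^{2g+1}\prod_j|Z_{a_j}|$, and the connected semisimple group $\M'$ acts trivially on it.

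By unitarity, $V_0$ with the operators $h(c)$ is a direct sum of irreducible systems, and the same is true of its transform by $\sigma$. Both have endomorphism algebra isomorphic to $\widetilde\Sy_1$, and $\widetilde\Sy_\sigma$ is the space of morphisms between them. Schur's lemma and the Cauchy--Schwarz inequality give $\dim\widetilde\Sy_\sigma\leq\dim\widetilde\Sy_1$. For minimal projections $p,p'\in\widetilde\Sy_1$ the space $p\widetilde\Sy_\sigma p'$ has dimension at most one and is stable under $\M'$. So $\M'$ acts trivially on $\widetilde\Sy_\sigma$.
\end{proof}

\section{The algebra of flat tensors}\label{sec-flat}

\subsection{Finite generation}

We use the following theorem of Coulembier, Stroi\'nski and Tubbenhauer \cite{CST}. An algebra in a fusion category which has no non-zero nilpotent ideal is a finite product of simple algebras and is exact, hence separable.

\begin{prop}\label{prop-HN}
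Let $\mathcal Y$ be a braided fusion category. Let $\N=\bigoplus_{d\geq0}\N_d$ be a graded commutative algebra with $\N_0=\one$, generated by an object $\N_1\in\mathcal Y$. Then the ring $R=\Hom(\one,\N)$ is finitely generated, and $\Hom(Y,\N)$ is a finitely generated $R$-module for every $Y\in\mathcal Y$.
\end{prop}

\begin{proof}
It suffices to show that $\N_d\subset R_+\N$ for some $d$. Indeed $\N/R_+\N$ then has finite length, and the second assertion follows from the graded Nakayama lemma. Moreover $R_{d'}=\sum_{0<j\leq d}R_jR_{d'-j}$ for $d'\geq d$, which gives the first.

Assume the contrary. By Zorn's lemma there is a maximal graded ideal among those containing $R_+\N$ and no $\N_d$. Let $B$ be the quotient. We have $B_d\neq0$ and $B_dB_{d'}=B_{d+d'}$ for all $d,d'$, and $\Hom(\one,B_d)=0$ for $d>0$. Every non-zero graded ideal of $B$ contains some $B_{\geq d}$, so it has infinite length.

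\textbf{Claim 1.} \emph{A homogeneous $B$-linear map $\tau\colon\mathcal I\to B$ of degree $r\neq0$, defined on a graded ideal $\mathcal I$, is zero.}

Otherwise the image of $\tau$ has infinite length, so its kernel is zero. Thus $\tau\colon B_j\to B_{j+r}$ is an isomorphism for large $j$. Identify these objects by $\tau$ and sum over the residues modulo $r$. Since $B$ is commutative and $\tau$ is $B$-linear, we obtain a non-unital algebra $C$ of finite length with $C^2=C\neq0$ and $\Hom(\one,C)=0$. In the quotient of $\one\oplus C$ by its largest nilpotent ideal, the image of $C$ is a non-zero ideal. By \cite{CST} it is a product of simple unital algebras, so it contains $\one$. This is a contradiction.

Choose a simple object $Y$ occurring in infinitely many $B_d$, and non-zero maps $f_i\colon Y\to B_{d_i}$ for $1\leq i\leq k$, with distinct $d_i$.

\textbf{Claim 2.} \emph{If the maps $g_i\colon U\to B$ satisfy $\sum_if_ig_i=0$ on $Y\otimes U$, then all $g_i$ vanish.}

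We use a shortest relation, as in Martindale's theory of prime rings. Let $P$ be the kernel of the graded $B$-linear map $\bigoplus_iB(-d_i)\to Y^*\otimes B$ defined by the $f_i$. If $P\neq0$, take a minimal set $I$ such that $P_I=P\cap\bigoplus_{i\in I}B(-d_i)$ is not zero. Each projection $P_I\to B(-d_i)$, for $i\in I$, is injective. If $I$ has two elements, comparing two projections contradicts Claim 1. If $I=\{i\}$, then $f_i$ annihilates some $B_{\geq d}$, so its image generates a non-zero ideal of finite length. This is impossible too, and $P=0$.

By Claim 2 and induction on the length, distinct words of equal length in the $f_i$ are linearly independent. In particular this holds for the $k!$ maps $f_{w(1)}\cdots f_{w(k)}\colon Y^{\otimes k}\to B$, with $w\in S_k$. By commutativity each of them is $f_1\cdots f_k$ composed with a braid. Hence $k!\leq\dim\End(Y^{\otimes k})\leq d_Y^{2k}$, which is false for large $k$.
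\end{proof}

\subsection{Gluing flat tensors}

Fix $t\geq1$ and consider the $\Gamma$-crossed braided fusion category
\[
\D=\bigoplus_{\gamma\in\Gamma}\C_\gamma^{\boxtimes t}\boxtimes\overline\C_\gamma^{\boxtimes t}.
\]
For $U\in\D$ we write $U_\B=U\cap(\B^{\boxtimes t}\boxtimes\overline\B^{\boxtimes t})$. To a $\Gamma$-surface we attach
\[
T(\Sigma)=V(\Sigma)^{\boxtimes t}\boxtimes\overline{V(\Sigma)}^{\boxtimes t}\in\D.
\]
The scalar ambiguities cancel in $T$, so that it is a functor on the groupoid of $\Gamma$-surfaces.

\begin{defi}
We set $\N=\bigoplus_{[\Sigma]}T(\Sigma)_{\Aut(\Sigma)}$, the sum of the coinvariants over all isomorphism classes of $\Gamma$-surfaces. It is graded by $g+n$, and also by the size.
\end{defi}

Boundary connected sum makes $\N$ an algebra. For the grading by $g+n$ it is generated in degree one, by the one-holed tori and the discs with one marked point. Changing the trivialization at the base point makes it $\Gamma$-equivariant. It is commutative because the crossed braiding is induced by a homeomorphism. So Proposition \ref{prop-HN} applies to $\N$ in the braided fusion category $\D^\Gamma$.

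Taking the holonomy in each factor defines the holonomy on $T(\Sigma)$ of any object of the neutral component of $\D$. Let $q\colon T(\Sigma)\to\N$ be the projection. A $\Gamma$-surface $\Sigma'$ with trivial boundary monodromy can be pushed along a loop $c$ of $\Sigma$. This is a homeomorphism of $\Sigma'\natural\Sigma$, which changes the trivialization of $\Sigma'$ by the monodromy of $c$ and induces $H_{T(\Sigma')}(c)$. Hence the product map $1\cdot q\colon\N_\B\otimes T(\Sigma)\to\N$ satisfies
\begin{equation}\label{eq-push}
(1\cdot q)\circ H_{\N_\B}(c)=1\cdot q\qquad\text{for all }c,
\end{equation}
where we use the equivariant structure of $\N_\B$.

\begin{prop}\label{prop-active}
Let $A$ be a quotient of $\N$ which is a connected \'etale algebra in $\D^\Gamma$. Suppose that $T(\Sigma)\to A$ is non-zero for some $\Sigma$ of positive size. Then $A_\B$ is active at every position.
\end{prop}

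\begin{proof}
Suppose that $A_\B$ is not active at some position, say the first; the conjugate positions are treated in the same way. We may assume that $\Sigma$ is a disc with a label $a$ which is not small, or a one-holed torus.

\smallskip
\emph{The disc.} In $\D$ the algebra $A$ is a product of connected separable algebras. We replace it by a factor containing the simple object $T(\Sigma)$. Let $A_1$ be its neutral component for the grading by $\Gamma$. It is graded by $\widehat Z^{2t}$, with neutral component $A_\B$. For both gradings, every non-zero component is an invertible bimodule over the neutral one. Indeed the neutral component is simple, and opposite components pair non-trivially into it because the trace form is non-degenerate.

Let $Y$ be the object $\ad$ in the first position. By Lemma \ref{lem-level}(2) and (4), $\Hom(Y,Y\otimes A_1)=\CC$. By assumption $Y$ centralizes $A_\B$. So its monodromy with a component $A_\chi$ of $A_1$ is an $A_\B$-linear endomorphism of $Y\otimes A_\chi$. By invertibility of $A_\chi$ this is a scalar, and the scalar is $1$ because $Y$ occurs in $Y\otimes Y$. Thus $Y$ centralizes $A_1$.

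The same argument now shows that the monodromy $Y\otimes A_\gamma\to\gamma(Y)\otimes A_\gamma$ has the form $u\otimes1$. By naturality this holds also for the monodromy of $\ad$ with $a$. Then $\ad$, and hence $\B$, centralizes $a\otimes a^*$. So $a$ is small, a contradiction.

\smallskip
\emph{The torus.} As $A$ has no nilpotent ideal, the map $T(\Sigma')\to A$ is non-zero for some unmarked surfaces $\Sigma'$ of arbitrarily large genus. In genus at least $|\Gamma|^2$ such a surface contains a trivially covered one-holed torus, by the argument of \cite[Section 6]{DT}. Namely, among $|\Gamma|$ handles some product of consecutive meridians has trivial monodromy, by the pigeonhole principle. This gives $|\Gamma|$ disjoint handles with trivially covered meridians, and one repeats the argument with their longitudes. So we may assume that $V(\Sigma)=F$.

For $k=1,2$, let $U_k\subset F^{\otimes k}$ be the orthogonal complement of the largest subobject which, placed in the first position, is killed by $T(\Sigma)^{\otimes k}\to A$. By Proposition \ref{prop-irr} it is stable under the mapping class group in genus $k$. We have $U_1\neq0$ and $U_2\subset U_1\otimes U_1$. Since $F\in\B$, our assumption says that $U_1$ is pointed.

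Let $\Omega$ be the set of $b$ such that $U_1$ projects non-trivially to $b\otimes b^*$, and fix $b\in\Omega$. A non-zero subobject of the \'etale algebra $A_\B$ has a non-zero square. So $U_2$ projects non-trivially to $b\otimes b^*\otimes b\otimes b^*$. Consider a non-zero projection $w$ of a map from a simple current $J$ to $U_2$. It has the form
\begin{equation}\label{eq-w}
w=\sum_{J_1\otimes J_2\cong J}w_{J_1}\,\iota_{J_1}\otimes\iota_{J_2},
\end{equation}
where $w_{J_1}\in\CC$, the $J_1,J_2$ lie in $Z_b$, and $\iota_{J_1}\colon J_1\to b\otimes b^*$ is an isometry. Let $c$ be the curve enclosing the two middle strands. It is non-separating and disjoint from the two meridians.

Suppose that $b$ is not fixed. Then \eqref{eq-w} has a single term, so $w$ is an eigenvector of the Dehn twist along $c$. This means that $\theta$ is scalar on $b^*\otimes b$. The monodromy of $b$ with $b^*$ is then scalar, and $b$ centralizes $b\otimes b^*$. If $b$ were not invertible, $b\otimes b^*$ would generate $\B$, whose centralizer is pointed. So $b$ is invertible. We conclude that every element of $\Omega$ is fixed or invertible.

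Suppose that $b$ is fixed. Let $p$ be the projection onto the summands of $b^*\otimes b$ which belong to $\Omega$, acting on the middle strands. The curve $c$ is carried to a meridian by a mapping class, so $pw=w$. The partial trace of $\iota_{J_1}\iota_{J_1}^*$ over either strand is $d_b^{-1}$ times the identity. Hence $\|p(\iota_{J_1}\otimes\iota_{J_2})\|^2=\nu_b(\Omega)$. There are at most $|Z|$ terms in \eqref{eq-w}, and they are orthogonal. Therefore
\[
\|w\|^2=\|pw\|^2\leq|Z|\,\nu_b(\Omega)\,\|w\|^2,
\]
which contradicts Lemma \ref{lem-level}(3).

So $\Omega$ consists of simple currents. Then $U_1$ is a non-zero subspace of $\Hom(\one,F)=\CC^{\mathrm{Irr}(\C_1)}$, supported on simple currents and stable under the $S$-matrix. The $S$-transform of a vector supported on simple currents is $d_\lambda$ times a function of the degree of $\lambda$ in $\widehat Z$. If the vector is not zero, the support of its transform therefore contains a whole graded component. This contradicts Lemma \ref{lem-level}(5).
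\end{proof}

\subsection{Flat tensors in large size}

\begin{prop}\label{prop-tensors}
For every $t$ there is $s_0(t)$ with the following property. If $\Sigma$ has trivial boundary monodromy and size at least $s_0(t)$, then
\[
\End(\VV^{\otimes t})^{\Aut(\Sigma)}\subset\sum_{\pi\in S_t}\pi\circ\Sy^{\otimes t}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to finite length.} Let $R=\Hom_{\D^\Gamma}(\one,\N)$, and let $I\subset R$ be the ideal spanned by the elements of positive size. The module $\widetilde R=\Hom_\D(\one,\N)$ equals $\Hom_{\D^\Gamma}(\CC[\Gamma],\N)$. By Proposition \ref{prop-HN} it is finitely generated over the finitely generated ring $R$. So its $I$-power torsion is finitely generated and killed by a power of $I$. It is thus concentrated in sizes below some $s_0(t)$.

Let $\Sigma$ have size at least $s_0(t)$. A non-zero element of the finite dimensional space $Q=\Hom(\one,T(\Sigma)_{\Aut(\Sigma)})$ survives in the localization of $\widetilde R$ at some maximal ideal not containing $I$. By Krull's intersection theorem, $Q$ injects into $\widetilde R/\mathfrak a\widetilde R$ for a finite product $\mathfrak a$ of such maximal ideals. The algebra $B=\N/\mathfrak a\N$ has finite length. We write again $q\colon T(\Sigma)\to B$ for the projection.

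An invariant $\phi\in\End(\VV^{\otimes t})$ is the same as an invariant functional on $\VV^{\otimes t}\otimes(\VV^*)^{\otimes t}=\Hom(\one,T(\Sigma))$, that is, a functional on $Q$. It therefore has the form $\lambda\circ q$ for a morphism $\lambda\colon B\to\one$ in $\D$.

\smallskip
\emph{Step 2: the structure of $B$.} By \cite{CST}, the quotient of $B$ by a nilpotent ideal is a product of connected \'etale algebras $A$ in $\D^\Gamma$. None of them is killed by $I$, so Proposition \ref{prop-active} applies to each. Apply $\Phi$ in all positions. The algebra $\Phi(B_\B)$ is equivariant for the group
\[
\Delta=\widetilde\Gamma\times_\Gamma\dots\times_\Gamma\widetilde\Gamma\qquad(2t\text{ factors}),
\]
which acts through $\sA^{2t}$. This group permutes transitively the connected factors of each $\Phi(A_\B)$. So all these factors are active at every position.

Lifting idempotents, we write $\Phi(B_\B)=\prod_jB_j$, where $B_j$ is a nilpotent extension of one such factor. Lemma \ref{lem-match} gives a permutation $\pi_j$ and a subalgebra $L_j=\boxtimes_iL_{\sigma_{ji}}$ of that factor. As $L_j$ is separable, its inclusion lifts to an algebra map $L_j\to B_j$. The lift is unique: two lifts are conjugate by a unit of $\Hom(\one,B_j)$, and $B_j$ is commutative.

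Since $L_j$ is a Frobenius algebra, the restriction of $\Phi(\lambda)$ to $B_j$ is the composite of an $L_j$-linear map $\lambda_j\colon B_j\to L_j$ with the projection $L_j\to\one$. We extend $\lambda_j$ by zero on the other factors. By \eqref{eq-L},
\[
\phi_j:=\lambda_j\circ\Phi(q)\in\Hom\bigl(V_0^{\boxtimes t}\boxtimes\overline V_0^{\boxtimes t},L_j\bigr)=\bigotimes_{i=1}^t\Hom(\sigma_{ji}(V_0),V_0).
\]
The operator $\phi$ is the sum of the operators $\pi_j\circ e^{\otimes t}\phi_je^{\otimes t}$. It remains to prove that $\phi_j\in\bigotimes_i\widetilde\Sy_{\sigma_{ji}}$.

\smallskip
\emph{Step 3: holonomy.} Fix $i,k\in\{1,\dots,t\}$. Let $X^{ik}\in\D^\Gamma$ be the object with $X$ in the $i$-th position, $\overline X$ in the $k$-th conjugate position and $\one$ elsewhere, where $X$ is as in Section \ref{subsec-sym}. For each $j$ with $\pi_j(i)=k$, the isomorphism $u_{\sigma_{ji}}$ defines through \eqref{eq-L} a map $\Phi(X^{ik})\to L_{\sigma_{ji}}\to B_j$. Let $\varepsilon\colon\Phi(X^{ik})\to\Phi(B_\B)$ be the sum of these maps.

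A pair $(\alpha,\beta)\in\sA^2$ carries $L_\sigma$ to $L_{\beta\sigma\alpha^{-1}}$ and $u_\sigma$ to $u_{\beta\sigma\alpha^{-1}}$. The data $\pi_j$, $\sigma_{ji}$ and $L_j\to B_j$ are uniquely determined by $B_j$. Hence $\varepsilon$ is $\Delta$-equivariant, and it comes from a $\Gamma$-equivariant morphism $X^{ik}\to B_\B$. By \eqref{eq-push} and the naturality of the holonomy, the product $\varepsilon\cdot\Phi(q)$ is invariant under the holonomy of $X^{ik}$. This holonomy is $h(c)$ in the $i$-th position, its conjugate in the $k$-th conjugate position, and the identity elsewhere.

Now take $k=\pi_j(i)$ and compose with $\lambda_j$. By $L_j$-linearity, $\varepsilon\cdot\Phi(q)$ becomes the tensor $\phi_j$ with its $i$-th factor $\psi$ replaced by $u_{\sigma_{ji}}\otimes\psi$. Its invariance is exactly the equation defining $\widetilde\Sy_{\sigma_{ji}}$, imposed on the $i$-th factor. This holds for every $i$, and the proof is complete.
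\end{proof}

\section{The monodromy of the sheaf of conformal blocks}\label{sec-mon}

\subsection{From flat tensors to the monodromy group}

We need one result from group theory. It is proved in \cite{BNRT} using \cite{GT}, and it depends on the classification of finite simple groups. If $W$ is a Hermitian space of dimension at least two, then no finite subgroup of $\mathrm{PU}(W)$ has the same invariants as $\mathrm{PU}(W)$ in $\End(W)^{\otimes6}$.

\begin{thm}\label{thm-main}
Let $\ell$ be large enough for Lemma \ref{lem-level}, and consider a labelled $\Gamma$-covering of size at least $s_0(6)$. Write $\VV=\bigoplus_iW_i\otimes M_i$ in such a way that $\Sy=\bigoplus_i\End(M_i)$. Then the derived group of the identity component of the monodromy group is $\prod_i\mathrm{SL}(W_i)$, and
\[
\sum_i(\dim M_i)^2\leq|\sA|\,|Z|^{2g+1}\prod_{j=1}^n|Z_{a_j}|.
\]
\end{thm}

\begin{proof}
Removing an unmarked disc from the base curve gives a $\Gamma$-surface $\Sigma$ with trivial boundary monodromy. The inequality is part of Proposition \ref{prop-sym}.

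Let $\m\subset\End(\VV)$ be the image of the complexified Lie algebra of $\M'$. Since $\M$ is compact, property (b) of Section \ref{subsec-MF} shows that $\m$ is the derived Lie algebra of the monodromy group. It commutes with $\Sy$ by Proposition \ref{prop-sym}, so $\m\subset\bigoplus_i\mathfrak{sl}(W_i)$.

The group $\mathcal U=\prod_i\mathrm U(W_i)$ commutes with $\Sy$. By Proposition \ref{prop-tensors}, every $\M$-invariant element of $\End(\VV)^{\otimes6}$ is $\mathcal U$-invariant. Tensoring with identities, we get the same statement for $\End(\VV)^{\otimes2}$. We apply it to the orthogonal projection of $\End(\VV)$ onto $\m$, and find that $\m$ is stable under $\mathcal U$. So $\m$ is the sum of some of the $\mathfrak{sl}(W_i)$.

Suppose that some $\mathfrak{sl}(W_i)\neq0$ is missing. The group $\M$ normalizes the commutant $\bigoplus_j\End(W_j)$ of $\Sy$ and permutes its factors. Let $\M_i\subset\mathrm{PU}(W_i)$ be the image of the stabilizer of $\End(W_i)$. Its Lie algebra is abelian. Summing an $\M_i$-invariant element of $\End(W_i)^{\otimes6}$ over the orbit of $i$ gives an $\M$-invariant element of $\End(\VV)^{\otimes6}$. Therefore $\M_i$ and $\mathrm{PU}(W_i)$ have the same invariants in $\End(W_i)^{\otimes6}$, and hence in $\End(W_i)^{\otimes2}$. In particular $\M_i$ acts irreducibly on $\mathfrak{sl}(W_i)$, so its abelian Lie algebra is zero. Thus $\M_i$ is finite, against the result quoted above.
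\end{proof}

\begin{cor}\label{cor-G2}
Let $G$ be of type $G_2$ and let $\ell$ be large. For every labelled covering of size at least $s_0(6)$, the projective monodromy is dense in $\mathrm{PU}(\VV)$.
\end{cor}

\begin{proof}
Here $Z$ is trivial and $\B_0=\C_1$. For $\ell>4$ this category has no non-trivial braided autoequivalence \cite{EM}. So $\dim\Sy\leq1$, and by Theorem \ref{thm-main} the image of the compact group $\M'$ is $\mathrm{SU}(\VV)$.
\end{proof}

\end{document}
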